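\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label={\normalfont(\roman*)},leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\op}{\mathord{\langle}}
\newcommand{\cl}{\mathord{\rangle}}
\newcommand{\clo}{\mathord{\rangle^{\!\circ}}}
\newcommand{\st}{\mathord{\ast}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\spr}{\rightsquigarrow}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Grids in optimal hypercubes]{Grids embed in their optimal hypercubes with bounded dilation}
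\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every grid, whatever its dimension and side lengths, embeds in the smallest hypercube with enough vertices, with dilation bounded by an absolute constant. We also show that words in one base can be encoded in any other base, with no wasted digit, so that changing one digit of a word changes boundedly many digits of its code.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Embedding grids in hypercubes is a classical problem in the theory of interconnection networks. One wants to place the vertices of an $a_1\times\dots\times a_d$ grid at distinct vertices of $\{0,1\}^m$, keeping neighbours close together. Gray codes keep neighbours adjacent if $m\geq\sum_i\lceil\log_2a_i\rceil$, and no smaller $m$ allows this. The \emph{optimal hypercube}, however, has dimension $\lceil\sum_i\log_2a_i\rceil$, and can be smaller by a factor exponential in $d$. The problem is to determine how far edges must be stretched when the optimal hypercube is used. An introduction to the subject can be found in \cite[Sec.~3.1]{Leighton}.

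Chan \cite{Chan89,Chan91} showed that stretching by a factor of $2$ suffices when $d=2$, and that a factor of $4d+O(1)$ suffices in general; see also \cite{BMS}. Miller, Pritikin and Sudborough \cite{MPS} lowered this to $3d$ for grids whose sides are all at least $2^{22}$. To our knowledge, no bound sublinear in $d$ has been proved for general grids, and it has remained open whether any dependence on $d$ is necessary.

The grid $3\times\dots\times3$ also arises in the study of succinct data structures, where the task is to store $n$ ternary digits in as few bits as possible. Dodis, P\u{a}tra\c{s}cu and Thorup \cite{DPT} use optimal space and read or update a digit by accessing $O(\log n)$ bits. Viola \cite{Viola} proved that if each digit can be read from $O(1)$ bits, then $\Omega(n)$ bits are wasted. We will see that there is no such obstruction for the number of bits which an update alters.

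\subsection{Dilation}
All graphs in this paper are finite and connected, and carry the shortest path metric. Products of graphs are Cartesian, so distances in the factors add up. We write $P_a$ for the path with $a$ vertices, and a \emph{grid} is a product of paths. We write $[k]$ for the complete graph on $\{0,1,\dots,k-1\}$. Thus $[k]^m$ is the set of words of length $m$ with the Hamming distance, and $[2]^m$ is the hypercube.

\begin{definition}
A graph $X$ \emph{embeds in a graph $Y$ with dilation $C$} if there is an injective $C$-Lipschitz map from the vertices of $X$ to the vertices of $Y$.
\end{definition}

\begin{example}\label{ex:blocks}
Since $3^5\leq2^8$, coding five digits at a time embeds $[3]^{5n}$ in $[2]^{8n}$ with dilation $8$. The image has density $(243/256)^n$. As no power of $3$ greater than $1$ is a power of $2$, every other fixed block length also gives an exponentially small density.
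\end{example}

\subsection{New results}
Our main theorem removes the dependence on the dimension. It places no restriction on the side lengths.

\begin{alphatheorem}\label{thm:grid}
For each integer $l\geq2$ there is a constant $C(l)$ such that, for all $m$, every grid with at most $l^m$ vertices embeds in $[l]^m$ with dilation $C(l)$. In particular, every grid embeds in its optimal hypercube with dilation bounded by an absolute constant.
\end{alphatheorem}

\begin{alphatheorem}\label{thm:base}
For all integers $k,l\geq2$ there is a constant $C(k,l)$ with the following property. Whenever $k^n\leq l^m$, there is an injection $f\colon[k]^n\to[l]^m$ such that changing one digit of any word $x$ changes at most $C(k,l)$ digits of $f(x)$.
\end{alphatheorem}

\begin{corollary}
Every product of cycles embeds in its optimal hypercube with dilation bounded by an absolute constant.
\end{corollary}
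\begin{proof}
A cycle of length $a$ embeds in $P_a$ with dilation $2$: go out along the odd vertices and return along the even ones. Do this in each factor and apply Theorem~\ref{thm:grid}.
\end{proof}

The proof builds an encoder which reads a word from left to right. At each moment the unused codewords, which we call holes, are exactly those ending in one of a list of rare patterns. A pattern can be arbitrarily long, which lets us represent the number of holes exactly and avoid the rounding losses of Example~\ref{ex:blocks}. It consists almost entirely of zeros, so moving a word into a hole changes few letters. One such move can trigger another, and chains of moves can be arbitrarily long. We arrange that all moves in a chain, except for the last, are the same two-letter switch. A final differencing step then reduces the cost of a whole chain to a constant.

Several ingredients have precedents. Markers are standard in finitary coding \cite{KS}, and rewriting rare subwords is the basis of the sequence replacement technique in constrained coding \cite{WI}. The differencing step is the one which defines the reflected Gray code. We use Hall's theorem to pass from evenly spread sets to injections of bounded displacement, as in \cite{Laczkovich}.

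\subsection{Future directions}
The constant produced by our argument is very large, and we have not tried to reduce it. It cannot be $1$, as the $3\times5$ grid shows.

\begin{question}
What is the least admissible value of $C(2)$ in Theorem~\ref{thm:grid}? Is it $2$?
\end{question}

We do not control the inverses of our embeddings. Benjamini, Cohen and Shinkar \cite{BCS} found a bi-Lipschitz bijection between the hypercube and a Hamming ball, and one may hope for a similar strengthening here.

\begin{question}
Can the injection in Theorem~\ref{thm:base} be made bi-Lipschitz, with constants depending only on $k$ and $l$?
\end{question}

\section{Preliminaries}

\subsection{Spreading}
We postpone the question of injectivity by working with the following relation.

\begin{definition}
For graphs $X,Y$ and $C\geq1$, we write $X\spr_CY$ if $\abs{X}/C\leq\abs{Y}\leq C\abs{X}$ and there exist a $C$-Lipschitz map $f\colon X\to Y$ and a coupling $(\mathbf x,\mathbf y)$ of the uniform distributions on $X$ and $Y$ such that $\dist(f(\mathbf x),\mathbf y)\leq C$ with probability $1$.
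\end{definition}

\begin{lemma}\label{lem:spread}
Let $X,Y,Z$ be graphs.
\begin{enumerate}
\item If $X\spr_CY$ and $Y\spr_{C'}Z$, then $X\spr_{(C+1)C'}Z$.
\item If $X\spr_CY$, then $X\times Z\spr_CY\times Z$.
\item If there is a $C$-Lipschitz bijection $X\to Y$, then $X\spr_CY$. If $\abs{Z}\leq C$, then $X\times Z\spr_CX$ and $X\spr_CX\times Z$.
\item If $X\spr_CY$ and $\abs{X}\leq\abs{Y}$, then $X$ embeds in $Y$ with dilation $3C$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), compose the maps and glue the couplings along $Y$. Parts (ii) and (iii) are immediate. For (iv), let $A\subseteq X$ and let $\Gamma(A)$ be the set of vertices within distance $C$ of $f(A)$. The coupling gives $\abs{\Gamma(A)}/\abs{Y}\geq\abs{A}/\abs{X}$, so $\abs{\Gamma(A)}\geq\abs{A}$. By Hall's marriage theorem there is an injection $g\colon X\to Y$ with $\dist(f(x),g(x))\leq C$ for all $x$. It is $3C$-Lipschitz.
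\end{proof}

We will also use Sekanina's theorem \cite{Sekanina}: the vertices of a finite connected graph can be listed so that consecutive ones are at distance at most $3$.

\subsection{Words}
Fix an integer $K\geq16$. From now on, implied constants depend only on $K$, and $X\spr Y$ means $X\spr_{O(1)}Y$. Put
\[
\delta=\tfrac12(K+1)^{-10},\qquad \eta=(K+1)^{-12}.
\]
Since $(1+1/K)^{10}<2$, we have
\begin{equation}\label{eq:constants}
\eta\leq K^{-12}\leq\delta/2,\qquad \delta K^{11}\geq2.
\end{equation}

Let $k_1,\dots,k_T\in\{K,K+1\}$. For $0\leq t\leq T$ put
\[
\Omega_t=[k_1]\times\dots\times[k_t],\qquad N_t=\abs{\Omega_t}.
\]
We regard elements of $\Omega_t$ as words, and denote concatenation by juxtaposition. The \emph{value} of $u\in\Omega_t$ is $\sum_iu_iN_{i-1}$; this identifies $\Omega_t$ with $\{0,\dots,N_t-1\}$. The \emph{weight} of a word is its number of non-zero letters. Note that $N_0+\dots+N_t\leq2N_t$.

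A \emph{cylinder of depth $s$} in $\Omega_t$ is a set $\Omega_sv\subseteq\Omega_t$, where $v$ is a fixed word, called the \emph{tail}. It has $N_s$ elements. A subset of $\Omega_t$ is \emph{simple} if it can be partitioned into cylinders, at most $3K^4$ of each depth, whose tails have weight at most $10$.

Three of the letters $1,\dots,K-1$ are designated as \emph{markers} and written $\op$, $\cl$ and $\st$. The other $K-4$ of them are \emph{plain}. A \emph{label} is a word of three plain letters. A \emph{pattern} is a word
\[
\op\,\lambda\,0^j\,\cl,\qquad\text{where $\lambda$ is a label and $j\geq5$.}
\]
Patterns have weight $5$ and length at least $10$. A \emph{pattern set} in $\Omega_t$ is a union of cylinders whose tails are patterns. A word ends in at most one pattern, so these cylinders are disjoint, and there are at most $(K-4)^3$ of each depth.

\begin{lemma}\label{lem:complement}
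Let $H\subseteq\Omega_t$ be a pattern set and let $Y=\Omega_t\setminus H$.
\begin{enumerate}
\item The set $Y$ is simple, with tails of weight at most $6$.
\item If $\abs{Y}\geq N_t/2$, then the uniform distributions on $Y$ and $\Omega_t$ can be coupled so that the two words always differ in $O(1)$ letters.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be the set of all suffixes of patterns, including the empty word. It contains at most $3(K-4)^3$ words of each length. For $y\in\Omega_t$, let $v$ be the longest suffix of $y$ that belongs to $V$. Assign to $y$ the cylinder whose tail is $v$ together with the preceding letter, or the cylinder $\{y\}$ if $v=y$. These cylinders partition $\Omega_t$, and each lies in $H$ or in $Y$. There are at most $3(K+2)(K-4)^3\leq3K^4$ of each depth, which proves (i).

For (ii), we may assume that $t\geq1$. One of the cylinders making up $Y$ is $\Omega_{t-1}0$. Subdivide it into $\{0^t\}$ and the cylinders $\Omega_sz0^{t-s-1}$ with $0\leq s\leq t-2$ and $z\neq0$. Now each of $Y$ and $\Omega_t$ is partitioned into cylinders, with at least one and at most $O(1)$ of each depth $s<t$. In either set, a uniformly random word lies in a cylinder of depth at most $s$ with probability between $N_s/N_t$ and $O(N_s/N_t)$. Hence the monotone coupling of the two depths $s,s'$ satisfies $\abs{s-s'}=O(1)$. Having chosen the depths and the cylinders, choose the two words with the same first $\min(s,s')$ letters. They differ in at most $\abs{s-s'}+12$ positions.
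\end{proof}

The next lemma exchanges any sparse simple set for a pattern set of exactly the same size.

\begin{lemma}\label{lem:transfer}
Let $E\subseteq\Omega_t$ be a simple set with $\abs{E}\leq2\delta N_t$, and let $\Lambda$ be a set of $K+1$ labels. Then there exist a pattern set $S\subseteq\Omega_t$, using only labels from $\Lambda$, and a bijection $\beta\colon S\to E$ with the following properties.
\begin{enumerate}
\item If $2N_s\leq\abs{E}$, then one of the cylinders of $S$ has depth $s$.
\item Suppose that $uv$ lies in a cylinder of $S$ of depth $s$, where $u$ has length $\max(s-5,0)$. Then $\beta(uv)=uv'$, where $v'$ depends only on $v$ and has weight at most $17$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $E\neq\emptyset$. Let $s_0$ be the largest integer with $N_0+\dots+N_{s_0}\leq\abs{E}$. As $N_{s_0}\leq(K+1)^{-10}N_t$, we have $s_0\leq t-10$. Expanding the remainder, which is less than $N_{s_0+1}$, in the mixed radix system gives
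\[
\abs{E}=\sum_{s=0}^{s_0}c_sN_s,\qquad 1\leq c_s\leq K+1.
\]
Let $S$ consist of $c_s$ cylinders of depth $s$ for each $s\leq s_0$, whose tails are patterns with distinct labels from $\Lambda$. Then (i) holds.

List the elements of each of $S$ and $E$ cylinder by cylinder, in order of non-increasing depth. Within a cylinder $\Omega_sw$, list the words $pw$ in decreasing order of the value of $p$. Let $\beta$ send the $j$-th element of $S$ to the $j$-th element of $E$.

Suppose that these two elements lie in cylinders of depths $s$ and $s'$ respectively. Put $\bar s=\max(s-5,0)$, and let $R=\abs{E}-j+1$ be the number of places from the $j$-th onwards. Then
\[
R\leq2(K+1)N_s<N_{s+2},\qquad R\leq6K^4N_{s'},
\]
and $R>N_{s-1}$ if $s\geq1$. Since $6K^4<K^5$, it follows that $s'\geq\bar s$.

In both lists, therefore, the cylinder containing the $j$-th element and all earlier cylinders have sizes divisible by $N_{\bar s}$. Consequently, in both lists the first $\bar s$ letters of the $j$-th element have value congruent to $-j$ modulo $N_{\bar s}$. So $\beta$ preserves these letters. Moreover, the $N_{\bar s}$ words obtained by varying these letters occupy the same block of consecutive places in the two lists. This shows that $v'$ depends only on $v$.

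Finally, write the $j$-th element of $E$ as $p'w'$, where $w'$ is the tail of its cylinder. The value of $p'$ is less than $R$, so all letters of $p'$ beyond position $s+2$ are zero. Thus $v'$ has weight at most $7+10$.
\end{proof}

\section{The encoder}\label{sec:encoder}

This section and the next are devoted to the following special case of the main theorem.

\begin{proposition}\label{prop:main}
Split $k_1,\dots,k_T\in\{K,K+1\}$ into $d$ consecutive blocks, each of length at least $12$, and let $b_i$ be the product of the $i$-th block. Suppose that $a_1,\dots,a_d$ are positive integers such that the ratios $\rho_i=(a_1\cdots a_i)/(b_1\cdots b_i)$ satisfy
\begin{equation}\label{eq:window}
\frac{1-\delta}{1+\eta}\leq\rho_i\leq1-\delta\qquad(1\leq i\leq d).
\end{equation}
Then $P_{a_1}\times\dots\times P_{a_d}\spr\Omega_T$.
\end{proposition}

\subsection{Input words}
We begin by modelling each path $P_{a_i}$ on a set of words. Input words may use one additional marker $\clo$, which is a duplicate of $\cl$ and never occurs in the output.

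Let the $i$-th block occupy positions $r+1,\dots,r+n$, and put $B_j=k_{r+j+1}\cdots k_{r+n}$, so that $B_0=b_i$ and $B_n=1$. Call the block \emph{overfull} if $a_i>b_i$. The first block is not overfull. Put
\[
e=\begin{cases}b_i+B_{12}-a_i&\text{if the block is overfull},\\ b_i-a_i&\text{otherwise}.\end{cases}
\]
For $i\geq2$, condition \eqref{eq:window} gives $\abs{a_i/b_i-1}\leq\eta$. Also, $\eta\leq B_{12}/b_i\leq K^{-12}$. Hence, by \eqref{eq:constants},
\begin{equation}\label{eq:e}
0\leq e/b_i\leq\delta+\eta\quad\text{if }i=1,\qquad 0\leq e/b_i\leq\delta/2\quad\text{if }i\geq2.
\end{equation}
Write $e=\sum_{j=1}^n\varepsilon_jB_j$ with $0\leq\varepsilon_j\leq K$. Since $e\leq(K+1)^{-10}b_i$, we have $\varepsilon_j=0$ for $j<10$. For each $j\geq10$, choose $\varepsilon_j$ words of the form $0^{j-2}\varphi$, where $\varphi$ consists of two plain letters, and call them \emph{forbidden}. No forbidden word is a prefix of another.

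For an overfull block we will also choose a pattern $w$ of length $12$. We write $w^\circ$ for the result of replacing its last letter with $\clo$.

A word on positions $r+1,\dots,r+j$, where $j\leq n$, is \emph{admissible} if it has no forbidden prefix and does not contain $\clo$. In an overfull block, the words which begin with $w^\circ$ and contain no further $\clo$ are admissible too. By the choice of $e$, there are exactly $a_i$ admissible words of length $n$.

These words form a connected graph under changes of a single letter. Indeed, all words without $\clo$ whose first letter is non-zero are admissible and are connected to each other, and every other admissible word differs from one of them in a single letter.

Let $X_t$ be the set of words of length $t$ whose part in each block is admissible. Applying Sekanina's theorem in each block, we obtain a bijection
\begin{equation}\label{eq:model}
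P_{a_1}\times\dots\times P_{a_d}\to X_T
\end{equation}
which is $3$-Lipschitz for the Hamming distance. For $t$ in the $i$-th block we have $\abs{X_t}/N_t\geq\rho_{i-1}(1-e/b_i)$, where $\rho_0=1$. By \eqref{eq:constants}, \eqref{eq:window} and \eqref{eq:e}, this gives
\begin{equation}\label{eq:sparse}
N_t-\abs{X_t}\leq2\delta N_t.
\end{equation}
None of this depends on the choice of $w$. That choice does not affect $X_t$ for $t<r+12$, and we will make it at step $r+12$ below.

\subsection{Filling the holes}
We construct by induction pattern sets $H_t\subseteq\Omega_t$ and maps $\Phi_t$ such that
\begin{equation}\label{eq:invariant}
\Phi_t\text{ restricts to a bijection }X_t\to Y_t:=\Omega_t\setminus H_t.
\end{equation}
It will be convenient to define $\Phi_t$ on \emph{all} input words of length $t$, that is, on $\prod_{s\leq t}([k_s]\cup\{\clo\})$. Its values lie in $\Omega_t$. We start with $H_0=\emptyset$.

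Suppose that the construction has been carried out before step $t$. Write $t=r+j$ with $1\leq j\leq n$, in the notation above. The \emph{target sets} at step $t$ are the following subsets of $\Omega_t$:
\begin{enumerate}[label={\normalfont(T\arabic*)}]
\item the set $H_{t-1}z$, for each letter $z\in[k_t]$ other than $\op$;
\item the set $H^*_t=\{u0\st : u\cl\in H_{t-1}\}$;
\item the set $Y_r0^{j-2}\varphi$, for each forbidden word $0^{j-2}\varphi$ of length $j$;
\item the set $H_rw$, if the block is overfull and $j=12$.
\end{enumerate}
These sets are simple; for (T3) this follows from Lemma~\ref{lem:complement}(i). Each has at most $2\delta N_t$ elements. For (T3) this holds because $N_r/N_t=B_j/b_i\leq e/b_i$, and for the others it follows from \eqref{eq:sparse} and \eqref{eq:invariant}.

There are at most $2K+2$ target sets, and $(2K+2)(K+1)\leq(K-4)^3$. We can therefore apply Lemma~\ref{lem:transfer} to each of them, using disjoint sets of labels. Taking the union, we obtain a pattern set $S_t\subseteq\Omega_t$ and a map $\beta_t\colon S_t\to\Omega_t$. It sends the part of $S_t$ associated with each target set bijectively onto that set.

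Before treating (T4), we need to specify $w$. In this case $i\geq2$ and $t=r+12$, and $\abs{X_{t-1}}\leq\rho_{i-1}N_{t-1}$. Hence
\[
\abs{H_{t-1}}\geq\delta N_{t-1}\geq\delta K^{11}N_r\geq2N_r.
\]
By Lemma~\ref{lem:transfer}(i), the pattern set associated with the target $H_{t-1}0$ has a cylinder of depth $r$. We let $w$ be its tail, so that $\Omega_rw\subseteq S_t$. Put
\[
H_t=\begin{cases}S_t\setminus\Omega_rw&\text{if the block is overfull and }j=12,\\ S_t&\text{otherwise}.\end{cases}
\]

Given an input word $x_1\dots x_t$, form the word $y=\Phi_{t-1}(x_1\dots x_{t-1})\,x_t$. We obtain $\Phi_t(x_1\dots x_t)$ from $y$ by the following rules.
\begin{enumerate}[label={\normalfont(R\arabic*)}]
\item If $x_t=\clo$, replace the last letter with $\cl$.
\item If $y\in H^*_t$, replace the last two letters $0\st$ with $\cl\op$.
\item If $y\in S_t$, replace $y$ with $\beta_t(y)$.
\end{enumerate}
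The three cases require different values of $x_t$, so at most one rule is applied. If none applies, $y$ is left unchanged.

\begin{lemma}
Property \eqref{eq:invariant} holds at step $t$.
\end{lemma}
\begin{proof}
Let $F$ be the union of the sets in (T3). No rule is applied on reading $0$, $\op$ or a plain letter. Hence, as $x$ runs through the words of $X_t$ with $x_t\neq\clo$, the word $y$ runs exactly once through
\[
Z=\Omega_t\setminus\bigl((H_{t-1}\times[k_t])\cup F\bigr).
\]
The two sets removed here are disjoint: the penultimate letter is $\cl$ in the first and is plain in the second. Words in $H^*_t$ and $S_t$ have penultimate letter $0$, so these two sets are disjoint subsets of $Z$.

Rule (R2) vacates $H^*_t$ and fills $H_{t-1}\op$. Rule (R3) vacates $S_t$. Through the targets (T1)--(T3), it fills the rest of $H_{t-1}\times[k_t]$, as well as $H^*_t$ and $F$. Thus, leaving (T4) aside, every word of $\Omega_t\setminus S_t$ is produced exactly once and no other word is produced.

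If the block is overfull and $j=12$, then (R3) also fills $H_rw$. The remaining inputs form the set $X_rw^\circ$, and (R1) sends them bijectively onto $Y_rw$. These two images partition $\Omega_rw$, as needed.
\end{proof}

We record two properties of the target sets.

Call a word \emph{open} if it ends in a non-empty prefix of $\op\lambda000\cdots$ for some label $\lambda$. Words in the target sets end in $\cl z$ with $z\neq\op$, in $\st$, in $0\varphi$, or in $\cl$. Hence
\begin{equation}\label{eq:closed}
\text{a word produced by (R3) is never open.}
\end{equation}

Secondly, all words in a given target set have the same last five letters. The label of the pattern at the end of $y\in S_t$ determines the target set into which $y$ is sent. Hence
\begin{equation}\label{eq:tail}
\text{the last five letters of $\beta_t(y)$ depend only on $t$ and the label of $y$.}
\end{equation}

\section{Changing one letter}\label{sec:lipschitz}

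Put $\Phi=\Phi_T$. We now describe how $\Phi(x)$ responds to a change of one letter of $x$, and then correct $\Phi$ to a Lipschitz map.

\subsection{Slots}
Let $x$ be an input word of length $T$. An interval of positions $(s,t]$ is a \emph{slot} of $x$ if $x_{s+1}\in\{\op,\st\}$ and the word $\op x_{s+2}\dots x_t$ is the tail of one of the cylinders which make up $H^*_t$ or $S_t$. We call the slot a \emph{link} in the first case and a \emph{transfer} in the second.

A slot has length at least $10$. It has markers at its two ends and nowhere else, so two slots of $x$ can share only an endpoint. Proceeding from left to right, call a slot \emph{active} if its first letter is $\op$ or if its first position is the last position of an active link.

\begin{lemma}\label{lem:slots}
In the computation of $\Phi(x)$, rule {\normalfont(R2)} is applied exactly at the last positions of active links, and rule {\normalfont(R3)} exactly at the last positions of active transfers.
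\end{lemma}
\begin{proof}
We use induction on the position. Suppose that $(s,t]$ is an active slot. After step $s+1$ the current word ends in $\op$, and no rule is applied at the interior positions of the slot. So the relevant rule is applied at step $t$.

Conversely, suppose that (R2) or (R3) is applied at step $t$ to a word $y$, because of a tail occupying $(s,t]$. Let $t'<t$ be the last earlier step, if any, at which one of these two rules was applied. If $t'>s$, then the word produced at step $t'$ is a prefix of $y$ and is open. By \eqref{eq:closed}, the rule was (R2). Thus $y_{t'}=\op$, which forces $t'=s+1$. It follows that $y$ agrees with $x$ on $(s+1,t]$, and that either $x_{s+1}=\op$ or an active link ends at $s+1$. Hence $(s,t]$ is an active slot.
\end{proof}

Let $U(x)\in\Omega_T$ be obtained from $x$ by replacing each $\clo$ with $\cl$, and the last two letters of each active link with $\cl\op$. The \emph{zone} of a transfer $(s,t]$ is the interval $(\max(s-5,0),t]$. By Lemma~\ref{lem:transfer}(ii), an active transfer reads and rewrites only its zone. We refer to the word it writes there as its \emph{output}.

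Rules (R1) and (R2) never alter the zone of an earlier active transfer. Therefore $\Phi(x)$ is obtained from $U(x)$ by writing the outputs of all active transfers into their zones, from left to right.

Two zones can overlap only within the last five positions of the earlier one. By \eqref{eq:tail}, the output of an active transfer $(s,t]$ is thus determined by the following data:
\begin{equation}\label{eq:local}
\parbox{0.8\textwidth}{the restriction of $U(x)$ to its zone, and the last position and label of the active transfer ending in $(s-5,s]$, if there is one.}
\end{equation}

\subsection{Junctions}
A \emph{junction} of a word $y\in\Omega_T$ is a pair of adjacent positions carrying $0\st$ or $\cl\op$. Its \emph{bit} is $0$ in the first case and $1$ in the second. To \emph{switch} a junction is to exchange these two possibilities. The first letter of a junction lies in $\{0,\cl\}$ and the second in $\{\st,\op\}$. Hence junctions do not overlap, and switching one does not change the set of junctions.

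\begin{lemma}\label{lem:chain}
Suppose that input words $x$ and $x'$ differ in exactly one position. Then $\Phi(x)$ can be turned into $\Phi(x')$ by changing $O(1)$ letters, then switching a possibly empty set of consecutive junctions, and then changing $O(1)$ more letters.
\end{lemma}
\begin{proof}
Let $p$ be the position where the words differ. The slots not containing $p$ are the same for $x$ and $x'$. Let $\mathcal C$ be the set of those among them which are active for exactly one of the two words.

A slot in $\mathcal C$ begins at the last position of an interval which is an active link for one word but not for the other. That interval either belongs to $\mathcal C$ or contains $p$. Following these links backwards, we reach a link that contains $p$ and ends to the right of $p$. It must end at the first marker to the right of $p$. At most one slot begins at any given position, so $\mathcal C$ is a single, possibly empty, chain $I_1,\dots,I_h$. The chain starts at this marker, each slot begins where the previous one ends, and all of them except possibly $I_h$ are links.

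Let $J$ be the union of $\{p\}$, the slots of $x$ or $x'$ containing $p$, and $I_1,\dots,I_h$. This is an interval, and $U(x)$ and $U(x')$ agree outside it. Inside it they differ only at $p$, at the last two positions of the links containing $p$, and at the junctions which end the links in $\mathcal C$. The latter junctions have opposite bits in the two words. They are consecutive junctions, since only zeros and plain letters lie between them.

Call a transfer \emph{near} if its zone meets $J$, and \emph{far} otherwise. Each of $x$ and $x'$ has $O(1)$ near transfers. Indeed, a transfer other than $I_h$ which does not contain $p$ shares at most an endpoint with $J$. If it is near, then it lies within distance $5$ of an end of $J$.

The active far transfers are the same for $x$ and $x'$, and they have the same data \eqref{eq:local}. To check the second item of the data, note that a transfer ending inside a far zone is not contained in $J$, so it does not contain $p$ and is not in $\mathcal C$. Thus the active far transfers have the same outputs for the two words.

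Let $\Psi(x)$ be obtained from $U(x)$ by writing, from left to right, only the outputs of active far transfers, and define $\Psi(x')$ likewise. These two words agree outside $J$, and on $J$ they equal $U(x)$ and $U(x')$ respectively. So $\Psi(x')$ is obtained from $\Psi(x)$ by switching a set of consecutive junctions and changing $O(1)$ letters.

It remains to compare $\Phi(x)$ with $\Psi(x)$. They can differ only in the zones of active near transfers. On such a zone, $U(x)$ has weight at most $10$ and the output of the transfer has weight at most $17$. At most $10$ of its positions belong to other zones. Hence both $\Phi(x)$ and $\Psi(x)$ have weight at most $27$ on this zone, however long it is. It follows that they differ in $O(1)$ letters. The same applies to $x'$.
\end{proof}

Define $D\colon\Omega_T\to\Omega_T$ as follows. If the junctions of $y$ have bits $\sigma_1,\dots,\sigma_q$, from left to right, replace these bits with
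\[
\sigma_1,\ \sigma_1+\sigma_2,\ \sigma_2+\sigma_3,\ \dots,\ \sigma_{q-1}+\sigma_q\pmod 2,
\]
and leave all other letters alone.

\begin{lemma}\label{lem:D}
The map $D$ is a bijection, and both $D$ and $D\circ\Phi$ are $O(1)$-Lipschitz.
\end{lemma}
\begin{proof}
The map $D$ preserves the set of junctions and acts invertibly on their bits, so it is a bijection. Changing one letter of $y$ destroys at most one junction and creates at most one. In $D(y)$ this affects only the letter itself, these junctions and the next junction. Switching a set of consecutive junctions of $y$ changes at most two bits of $D(y)$. The claim about $D\circ\Phi$ now follows from Lemma~\ref{lem:chain}, since $\Phi$ is defined on all input words.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Composing \eqref{eq:model} with $D\circ\Phi$ gives an $O(1)$-Lipschitz map from the grid to $\Omega_T$. By \eqref{eq:invariant}, it is a bijection onto $D(Y_T)$, and $\abs{Y_T}=\rho_dN_T\geq N_T/2$. Lemma~\ref{lem:complement}(ii) couples the uniform distributions on $Y_T$ and $\Omega_T$ within distance $O(1)$. Applying the Lipschitz bijection $D$ to both words, we obtain such a coupling for $D(Y_T)$ and $\Omega_T$.
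\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Take $K=l^4$. Since $K$ and $K+1$ are coprime, $\theta=\log_K(K+1)$ is irrational. We apply Proposition~\ref{prop:main} twice: first to reduce an arbitrary grid to the two bases $K$ and $K+1$, and then to eliminate the base $K+1$.

\begin{lemma}\label{lem:first}
For every grid $G$ there exist $u,v\geq0$ with $G\spr[K]^u\times[K+1]^v$.
\end{lemma}
\begin{proof}
Finitely many non-negative multiples of $\theta$ suffice to meet every arc of length $\log_K(1+\eta)$ in $\mathbb R/\mathbb Z$. Hence there is a constant $A=A(K)$ such that, for every real $\xi\geq A/2$, the interval $[\xi,(1+\eta)\xi]$ contains a product of at least $12$ factors from $\{K,K+1\}$.

Collect the sides of $G$ smaller than $A$ into groups with product in $[A,A^2)$, leaving a remainder with product less than $A$. By Lemma~\ref{lem:spread}(iii), we may discard the remainder. If no sides are left, we take $u=v=0$. Otherwise, map the subgrid corresponding to each group bijectively onto a path. Any such bijection is $A^2$-Lipschitz, and so is the product of these bijections. We may therefore assume that $G=P_{a_1}\times\dots\times P_{a_d}$ with all $a_i\geq A$.

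Starting from $\rho_0=1$, choose $b_1,\dots,b_d$ in turn. At step $i$, put
\[
\xi=\frac{a_i\rho_{i-1}}{1-\delta}\geq\frac A2,
\]
and let $b_i\in[\xi,(1+\eta)\xi]$ be a product as above. Then $\rho_i=\rho_{i-1}a_i/b_i$ satisfies \eqref{eq:window}, and Proposition~\ref{prop:main} applies.
\end{proof}

\begin{lemma}\label{lem:second}
For every $v\geq0$ there exists $u'\geq0$ with $[K+1]^v\spr[K]^{u'}$.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the set of positive integers $n$ for which there is an integer $g(n)$ with
\[
\frac{1-\delta}{1+\eta}\leq\frac{(K+1)^n}{K^{g(n)}}\leq1-\delta.
\]
This is the set of times at which the rotation by $\theta$ visits a fixed arc, so it has bounded gaps. Choose $0=n_0<n_1<\dots<n_d\leq v$ with $n_1,\dots,n_d\in\mathcal N$, such that the differences $n_i-n_{i-1}$ lie between $13$ and $O(1)$, and $v-n_d=O(1)$. Discard the last $v-n_d$ coordinates. If $d=0$, we are done.

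Otherwise, put $g(0)=0$ and
\[
a_i=(K+1)^{n_i-n_{i-1}},\qquad b_i=K^{g(n_i)-g(n_{i-1})}.
\]
Then \eqref{eq:window} holds, and $b_i\geq a_i/2\geq K^{12}$. Since $a_i=O(1)$, there is an $O(1)$-Lipschitz bijection $[K+1]^{n_d}\to P_{a_1}\times\dots\times P_{a_d}$. It remains to apply Proposition~\ref{prop:main} with all $k_t$ equal to $K$.
\end{proof}

Let $G$ be a grid. It is enough to treat the least $m$ with $\abs{G}\leq l^m$. Combine Lemmas~\ref{lem:first} and~\ref{lem:second} using Lemma~\ref{lem:spread}, and write each base-$K$ digit as four base-$l$ digits. This gives $G\spr[l]^{m'}$ for some $m'$. In particular, $\abs{G}$ and $l^{m'}$ are within a bounded factor of each other, so $\abs{m-m'}=O(1)$. Adding or removing $\abs{m-m'}$ coordinates by Lemma~\ref{lem:spread}(iii), we obtain $G\spr[l]^m$. By Lemma~\ref{lem:spread}(iv), $G$ embeds in $[l]^m$ with dilation bounded in terms of $l$ alone.
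\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
The identity map $[k]^n\to P_k\times\dots\times P_k$ is $(k-1)$-Lipschitz. Composing it with the embedding from Theorem~\ref{thm:grid}, we obtain the claim with $C(k,l)=(k-1)C(l)$.
\end{proof}

\end{document}
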